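\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\calclayout

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\ee{\mathbf e_1}
\newcommand\bV{\mathbf V}
\newcommand\sU{\mathsf U}
\newcommand\sS{\mathsf S}
\newcommand\sI{\mathsf I}
\newcommand\sN{\mathsf N}
\newcommand\cA{\mathcal A}
\newcommand\cY{\mathcal Y}
\newcommand\eps{\varepsilon}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Blow-up for inhomogeneous Navier-Stokes equations]{Finite time blow-up for inhomogeneous incompressible Navier-Stokes equations without vacuum}
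\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional inhomogeneous incompressible Navier-Stokes equations, with constant viscosity and no external force, have strong solutions that blow up in finite time. The initial velocity is smooth and compactly supported. The initial density lies between two positive constants, is constant outside a ball, and is smooth except at one point. Thus the global $L^1$-in-time estimate for the Lipschitz seminorm of the velocity, known for small critical data, fails for large data. The density is a self-similar network of light channels in a heavy fluid. At each scale, a Kelvin-Helmholtz instability stores a pressure impulse and passes it on to the next scale, shortened and amplified.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large data problem for the three-dimensional inhomogeneous incompressible Navier-Stokes equations
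\begin{equation}\label{INS}
\left\{\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=0, &&\text{in } (0,\infty)\times\R^3,\\
&\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=0, &&\text{in } (0,\infty)\times\R^3,\\
&\divg u=0, &&\text{in } (0,\infty)\times\R^3,\\
&(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$ of a mixture of incompressible fluids with a common viscosity. We exclude vacuum by assuming that, for some $m\in(0,1)$,
\begin{equation}\label{bounds}
m\le\rho_0\le 1/m .
\end{equation}
The question is whether the solution stays regular, and in particular whether
\begin{equation}\label{Lip}
\int_0^T\|\nabla u(t)\|_\infty\,dt<\infty\quad\text{for every } T<\infty .
\end{equation}

Let us recall what is known. Global weak solutions go back to Kazhikhov \cite{Kaz} and Lions \cite{Lions}, and strong solutions to Ladyzhenskaya and Solonnikov \cite{LS}. Under \eqref{bounds} alone, Danchin and Mucha \cite{DM} and Paicu, Zhang and Zhang \cite{PZZ} showed that a smooth velocity generates a unique local solution. It is global in two dimensions, and in three dimensions if the velocity is small \cite{PZZ}. Zhang \cite{Zhang} obtained global solutions for $u_0$ small in the critical space $\dot B^{1/2}_{2,1}$. For such velocities Xu \cite{Xu} proved the estimate
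\[
\int_0^\infty\|\nabla u(t)\|_\infty\,dt\lesssim\|u_0\|_{\dot B^{1/2}_{2,1}}
\]
when $\rho_0-1\in\dot B^{3/2}_{2,1}$ has arbitrary size, and asked what happens for discontinuous densities. Well-posedness for merely bounded densities was then established by Danchin and Wang \cite{DW}, and for velocities small in $\dot H^{1/2}$ or $\dot B^{1/2}_{2,\infty}$ in \cite{HSWZ,HSWZZ}. See \cite{Hu} for still rougher velocities. So, for small velocities, a density satisfying \eqref{bounds} is no obstacle to global regularity.

Singularities are known for several neighboring problems. They occur for the Navier-Stokes inequality \cite{Sch}, for an averaged Navier-Stokes equation \cite{Tao}, and for compressible viscous fluids \cite{MRRS}. Recent preprints report blow-up for the inhomogeneous Euler equations \cite{E2,E3}, and OpenAI has announced blow-up for the classical Navier-Stokes equations with a smooth external force (see the account in \cite{AI}). Nonunique weak solutions of \eqref{INS} outside the class of bounded densities are constructed in \cite{Li}. None of these results concerns strong solutions of the unforced system \eqref{INS} under \eqref{bounds}. We show that such solutions can blow up.

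\subsection{Main results}

\begin{definition}\label{strong}
Let $\rho_0$ satisfy \eqref{bounds}. A solution of \eqref{INS} on $[0,T)$ is \emph{strong} if $m\le\rho\le1/m$ and, for every $T'<T$,
\[
u\in L^\infty(0,T';H^2),\qquad \partial_tu\in L^\infty(0,T';L^2)\cap L^2(0,T';H^1).
\]
\end{definition}

Every divergence free $u_0\in H^2(\R^3)$ generates a unique maximal strong solution (Lemma \ref{local}).

\begin{theorem}\label{main}
There exist $m\in(0,1)$, a density $\rho_0\in C^\infty(\R^3\setminus\{0\})$ that satisfies \eqref{bounds} and equals $1$ outside a ball, and a divergence free $u_0\in C_c^\infty(\R^3)$, such that the maximal strong solution of \eqref{INS} has a finite lifespan $T^*$. Moreover, for some $c,\gamma>0$,
\[
\int_0^{T^*}\|\nabla u(t)\|_\infty\,dt=\infty\qquad\text{and}\qquad \|u(t)\|_{3}\ge c\,(T^*-t)^{-\gamma}\ \text{ for $t$ near } T^*.
\]
\end{theorem}

\begin{remark}
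Hence the smallness of the velocity cannot be removed from the three-dimensional theorems of \cite{PZZ,Zhang,DW,HSWZ,HSWZZ} on bounded densities. Since $\dot B^{1/2}_{2,1}\subset\dot H^{1/2}\subset L^3$, these critical norms also blow up at a power rate.
\end{remark}

\begin{remark}
Our density has no limit at the origin, and $m$ is very small and not explicit. The theorem does not decide whether a continuous density, in particular a constant one, can lead to blow-up.
\end{remark}

For smooth densities, which belong to the class of \cite{Xu}, the proof shows that there is no large data estimate that depends on the density only through \eqref{bounds}.

\begin{theorem}\label{smooth}
With the same $m$ and $u_0$, there are densities $\rho_0^N\in1+C_c^\infty(\R^3)$ satisfying \eqref{bounds} and a bounded sequence $T_N$ such that the solutions $u^N$ are smooth on $[0,T_N]$ and
\[
\int_0^{T_N}\|\nabla u^N(t)\|_\infty\,dt\to\infty,\qquad \|u^N(T_N)\|_3\to\infty .
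\]
\end{theorem}

\subsection{Strategy of the proof}

By rescaling we may take any viscosity $\nu>0$ and any constant value of the density at infinity. We write $u=\eps v$ with $\eps$ small, and $b=\rho^{-1}$. The system becomes
\begin{equation}\label{vINS}
\partial_t\rho+\eps v\cdot\nabla\rho=0,\qquad \partial_tv+b\nabla p=\nu b\Delta v-\eps v\cdot\nabla v,\qquad \divg v=0 .
\end{equation}

\subsubsection{Networks}
If $\eps=\nu=0$, a flow started from rest is $v=-b\nabla\phi$, where $\phi=\int p\,dt$ and $\divg(b\nabla\phi)=0$. This is electrical conduction. Light fluid is a wire, heavy fluid is an insulator, and a cube of unit density is a resistor whose conductance is its side length. We call differences of $\phi$ \emph{voltages}. A voltage is a velocity times a length, so it is invariant under the scaling of \eqref{INS}. The operator $\divg(b\nabla)$, which has to be tamed in \cite{Xu}, is thus used here to carry signals between scales. We place a copy of one finite network, called a \emph{stage}, at each scale $K^{-j}$, and connect its output to the input of the next copy. Conductances decrease by the factor $K$ from one stage to the next, so a stage hardly feels its successor. This is where the dimension matters.

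\subsubsection{Delay and gain}
Some cubes are filled with thin layers of different densities, parallel to the current. A voltage makes the layers slide, and the resulting shear flow is unstable. If the layers carry an exponentially small corrugation, nothing is seen for a long time, and then the current changes abruptly. The corrugation is stored in the density, so viscosity does not erase it. Placed in a Wheatstone bridge, such a cube turns a slow signal into a fast one.

The fast signal is weak, and by the maximum principle no network of resistors can amplify it. However, the instability leaves behind a current that persists at zero voltage (Lemma \ref{quadratic}). We add up these currents along the paths of a random walk and obtain a network with arbitrarily large voltage gain (Proposition \ref{booster}). The voltage then grows by a factor of at least $8$ at each stage, while the time scale shrinks by a factor of at least $8K^2$.

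\subsubsection{Return to the Navier-Stokes equations}
The Reynolds number grows along the cascade, so viscosity is negligible in the stages that are working. It dominates in the much smaller stages that are waiting, and we must show that they are not damaged. They are shielded because the bridges are balanced (Lemma \ref{decay}). Errors do not accumulate, because the shape of each signal is dictated by an unstable manifold and not by the previous signal. This allows us to close a bootstrap argument by compactness.

The idea of a fluid machine that triggers a smaller and faster copy of itself is due to Tao \cite{Tao}, and self-similar transfer through the pressure appears in Scheffer \cite{Sch}. The realization of networks by media of high contrast is classical in homogenization \cite{CS}. We also borrow the Lagrangian point of view of Ebin and Marsden \cite{EM}, its use for unstable manifolds by Lin and Zeng \cite{LZ}, and the method of additional fast variables \cite{Scho}.

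\medskip
\noindent{\bf Organization of the paper:} Section \ref{S2} contains preliminaries. Section \ref{S3} studies layered cubes and finite networks of them, and Section \ref{S4} the idealized cascade. In Section \ref{S5} we define the initial data and prove the elliptic estimates. Section \ref{S6} contains the a priori estimates for \eqref{vINS}, and the theorems are proved in Section \ref{S7}. An interior estimate is proved in Appendix \ref{App}.

\medskip
\noindent{\bf Notations:} We write $f\lesssim g$ for $f\le Cg$, and $f\simeq g$ if $f\lesssim g\lesssim f$. The $L^p$ norm is $\|\cdot\|_p$. For a function of time,
\[
h^*(t)=\sup_{t'\le t}|h(t')|,\qquad \sn{h}_t=h^*(t)+\int_{-\infty}^th^* .
\]
Fast variables $y$ belong to $\T^2=(\R/3\pi\mathbb Z)\times(\R/2\pi\mathbb Z)$. The mean in $y$ is $\langle\cdot\rangle$, and $\{f,g\}=\partial_{y_1}f\,\partial_{y_2}g-\partial_{y_2}f\,\partial_{y_1}g$.

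\section{Preliminaries}\label{S2}

\subsection{Strong solutions}

\begin{lemma}[see \cite{DM,PZZ,LS}]\label{local}
Let $\rho_0$ satisfy \eqref{bounds} and let $u_0\in H^2$ be divergence free. Then \eqref{INS} has a unique maximal strong solution. Its norms in Definition \ref{strong} on $[0,T]$ are bounded in terms of $m$, $T$, $\|u_0\|_{H^2}$ and $\int_0^T\|u\|_\infty^2\,dt$, and it continues as long as this integral is finite. If $\rho_0-1$ and $u_0$ belong to $C_c^\infty$, the solution is smooth, with $u\in H^k$ for all $k$.
\end{lemma}

The integral enters through the inequality $\frac{d}{dt}\|\nabla u\|_2^2\le m^{-1}\|u\|_\infty^2\|\nabla u\|_2^2$. We also use the Bogovski\u{\i} operator and the $W^{2,p}$ estimates for the Stokes Dirichlet problem in a ball \cite{Galdi}, and periodic homogenization of $\divg(b\nabla)$ \cite{JKO}.

\subsection{An interior estimate}

The next estimate is uniform in the viscosity.

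\begin{lemma}\label{interior}
Let $s\ge4$ be an integer and let $O'\subset O\subset\R^3$ be open, with $\operatorname{dist}(O',\partial O)\ge d>0$. Let $(\rho,v,p)$ be a smooth solution of \eqref{vINS} on $[0,T]\times O$, with arbitrary positive numbers $\bar\eps,\bar\nu$ in place of $\eps,\nu$. With all norms taken on $O$, suppose that
\[
\rho+\rho^{-1}+\|\nabla\rho\|_{H^{s-1}}+\bar\eps\int_0^T\|\nabla v\|_\infty\le A,\qquad \bar\eps\int_0^T\|v\|_\infty\le \frac{d}{100s},
\]
and that $\|\nabla p\|_2\le P'+\bar\nu P''$. Then, with $C=C(s,d,A)$,
\begin{multline*}
\|v\|_{L^\infty_TH^s(O')}+\sqrt{\bar\nu}\,\|v\|_{L^2_TH^{s+1}(O')}\\
\le C\Big(\|v(0)\|_{H^s(O)}+\|P'\|_{L^1_T}+\sqrt{\bar\nu}\,\|P''\|_{L^2_T}+\sqrt{\bar\nu}\,\|v\|_{L^2_TL^2(O)}\Big).
\end{multline*}
\end{lemma}

\section{Layered boxes and their networks}\label{S3}

\subsection{The cell problem}

The motion of the thin layers is described by
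\begin{equation}\label{cell}
\left\{\begin{aligned}
&\partial_t\varrho+rV\cdot\nabla_y\varrho=0,\qquad \divg_yV=0,\qquad \langle\varrho V\rangle=E,\\
&\varrho(\partial_tV+rV\cdot\nabla_yV)+\nabla_yq=\partial_tE
\end{aligned}\right.
\end{equation}
on $\T^2$. Here $V\in\R^3$, the number $r>0$ is the \emph{rate}, and $E(t)$ is the \emph{field}. Let $a(y_2)=1+\kappa\sin y_2$, with $\kappa$ small. In our solutions $1/\varrho$ is an area-preserving rearrangement of $a$, and $\varrho V_3=E_3$. Thus $\langle V_3\rangle=E_3$, and the third component plays no further role.

Let $X=y+\xi$ be a flow of $rV$ such that $\varrho\circ X=1/a$. Set $\bV=V\circ X$ and $\Omega=\curl_y(\varrho V)\circ X$. Then \eqref{cell} becomes
\begin{gather}
\{\bV_1,X_2\}+\{X_1,\bV_2\}=0,\quad \{\bV_1/a,X_1\}+\{\bV_2/a,X_2\}=\Omega,\quad \langle\bV/a\rangle=E,\label{divcurl}\\
\partial_tX=r\bV,\qquad \partial_t\Omega=\tfrac r2\{1/a,|\bV|^2\}.\label{ode}
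\end{gather}
Let $\cY_s$ be the space of $z=(\xi,\Omega)\in H^{s+1}\times H^s$ such that $\Omega$ has zero mean in $y_1$; this property is preserved by \eqref{ode}. The system \eqref{divcurl} is a uniquely solvable linear elliptic system with coefficients $\nabla X$. So for $s\ge2$, $\bV\in H^{s+1}$ is a smooth function of $(z,E)$, linear in $(\Omega,E)$. Hence \eqref{ode} is an ordinary differential equation in $\cY_s$, in which $E$ is not differentiated.

If $E=U(t)\ee$, then $V=Ua\ee$ is a solution. Given $U$, we call $\tau=r\int U\,dt$ the \emph{strain}. Composing $X$ and $\Omega$ with $(y_1-\tau a,y_2)$ leaves \eqref{divcurl} unchanged. In these \emph{moving labels},
\begin{equation}\label{moving}
D\xi=r(\bV-Ua\ee),\qquad D\Omega=\tfrac r2\{1/a,|\bV|^2\},\qquad D=\partial_t+rUa\,\partial_{y_1}.
\end{equation}
Let $L$ be the generator of the linearization of \eqref{moving} at $z=0$ for $r=U=1$ and $E=\ee$.

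\begin{lemma}\label{spectrum}
If $\kappa$ is small, there are $\lambda>0$, $c\in\R$ and invariant splittings $\cY_s=\cY^+\oplus\cY^0_s\oplus\cY^-$, $s\ge0$, with the following properties. The planes $\cY^\pm$ consist of smooth functions with $\divg\xi=0$. On $\cY^+$ we have $L=\lambda-c\,\partial_{y_1}$. On $\cY^-$, $\|e^{tL}\|\lesssim e^{-0.9\lambda t}$ for $t\ge0$, and on $\cY_s^0$, $\|e^{tL}\|\lesssim e^{0.1\lambda|t|}$.
\end{lemma}

\begin{proof}
On functions independent of $y_1$ we have $L=0$. On the other modes we replace $\Omega$ by $\Xi=\curl(V'/a)=\Omega+\partial_{y_2}(\xi_2a'/a)$, where $V'$ is the perturbation of the Eulerian velocity. The equations become
\[
D\Xi=(a'/a)'\,V_2',\qquad D\xi=V'+\xi_2a'\ee .
\]
The first is a compact perturbation of a transport equation whose group grows polynomially. The second, with $V'$ given, also has polynomial growth, and $D\divg\xi=0$. So it suffices to locate the eigenvalues of the first equation off the imaginary axis \cite[Chapter V]{EN}.

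For the wave number $k\in\frac23\mathbb Z$ in $y_1$, an $L^2$ estimate bounds their real parts by $C\kappa/|k|$. For fixed $k$, add $ik$ to the generator and divide by $\kappa$. As $\kappa\to0$ the result converges in norm to $-ik\sin y_2\,(1+\Delta^{-1})$, the Euler operator linearized at the Kolmogorov flow. This operator preserves the form $((1+\Delta^{-1})\Xi,\Xi)$, which must vanish on its stable and unstable spaces. The form is definite for $|k|\ge4/3$, and is nondegenerate with one negative direction for $|k|=2/3$. Hence these spaces are trivial in the first case and have complex dimension at most one in the second. For $|k|=2/3$ there is a pair of real eigenvalues $\pm\lambda_0\neq0$ by \cite{MS,FSV}. The lemma follows by perturbation.
\end{proof}

We fix such a $\kappa$. Write $\|\cdot\|_a$ and $(\cdot,\cdot)_a$ for the norm and the product of $L^2(\T^2)$ with weight $1/a$ and normalized measure. The pressure $q$ of the shear flow is constant. So for any $U(t)$, a solution of the linearized problem with $\divg\xi=0$ satisfies $a^{-1}D^2\xi+\nabla q'=0$. For two such solutions,
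\begin{equation}\label{convex}
\frac12\frac{d^2}{dt^2}\|\xi\|_a^2=\|D\xi\|_a^2,\qquad \frac{d}{dt}\big[(\xi,D\tilde\xi)_a-(D\xi,\tilde\xi)_a\big]=0 .
\end{equation}
In particular $\|\xi\|_a$ is convex in $t$.

For flat layers and $\Omega=0$ we have $\langle V\rangle=\mathbb AE$, where $\mathbb A=\operatorname{diag}(1,\langle 1/a\rangle^{-1},1)$. In general we put $J=\langle V\rangle-\mathbb AE$. This is a smooth function of $(z,E)$, invariant under translations in $y_1$. Its differential at $z=0$ therefore sees only the mean of $\xi$ in $y_1$, and it vanishes when this mean is divergence free. So it is a linear functional of $\divg\xi$. We subtract from $J$ the same functional of $\det\nabla X-1$, which changes nothing on area-preserving states. Then, for small $\xi$,
\begin{equation}\label{Jquad}
|J|\lesssim\|\xi\|\big(\|\xi\|\,|E|+\|\Omega\|\big).
\end{equation}

\begin{lemma}\label{quadratic}
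Let $0\ne z^+\in\cY^+$. There are $p_1,p_2>0$ such that, for $z=\alpha z^+$ and $E=U\ee$,
\[
J_1=-\big(p_1\alpha^2+O(\alpha^3)\big)U-\big(p_2\alpha^2+O(\alpha^3)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{Jquad} we may compute $p_1,p_2$ at points $\alpha z^++O(\alpha^2)$ of the unstable manifold of the semilinear equation \eqref{moving} with $r=1$, $E=\ee$. There, conservation of energy gives $\|V\|^2=\langle a\rangle=1$, where norms are taken in $L^2(\varrho)$. Write $V=V^\circ+V^\bullet$, the two terms corresponding to $(\Omega,E)=(0,\ee)$ and $(\Omega,0)$. Then $V^\circ$ is the orthogonal projection of $\ee/\varrho$ on divergence free fields. Hence
\[
1-\langle V^\circ_1\rangle=\|V^\circ-\ee/\varrho\|^2,\qquad 1=\langle V_1^\circ\rangle+2\langle V_1^\bullet\rangle+\|V^\bullet\|^2 .
\]
Let $\xi$ be the displacement of $z^+$ and let $\mathcal P$ be the projection on divergence free fields for $(\cdot,\cdot)_a$. To first order $V-\ee/\varrho=\alpha D\xi$, so $V^\bullet=\alpha\mathcal PD\xi$. It follows that
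\[
p_1=\|(1-\mathcal P)D\xi\|_a^2,\qquad 2p_2=2\|\mathcal PD\xi\|_a^2-\|D\xi\|_a^2 .
\]
Since $\divg D\xi=a'\partial_{y_1}\xi_2\ne0$, we have $p_1>0$. Next, $D\xi=\lambda\xi+(a-c)\partial_{y_1}\xi$, the two terms are orthogonal, and $\|D\xi\|_a^2=2\lambda^2\|\xi\|_a^2$ by \eqref{convex}. Therefore
\[
p_2=\|\mathcal P\big((a-c)\partial_{y_1}\xi\big)\|_a^2 .
\]
If this vanished, the stream function $\Psi$ of $\partial_{y_1}\xi$ would solve $\divg(a^{-1}(a-c)\nabla\Psi)=0$. Multiplying by $\Psi$ and integrating over $\{a>c\}$ and $\{a<c\}$ separately would give $\xi=0$.
\end{proof}

\subsection{Boxes}

Fix concentric cubes $Q_0\Subset Q_1\Subset\dots\Subset Q_4\Subset Q=(0,1)^3$. Take $\chi\in C_c^\infty(Q_0)$ with $\int\chi^2=1$, and $\chi_1\in C_c^\infty(Q_1;[0,1])$ equal to $1$ on $Q_0$. Let $\Phi_t$ be the flow of a smooth divergence free field $\xi_*$ on $\T^2$, chosen in Lemma \ref{growth}. A \emph{layered box} with rate $r$ and \emph{seed} $\varsigma$ is a family of cell problems indexed by $x\in Q$. It starts from rest at $t=-\infty$, with
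\begin{equation}\label{seed}
1/\varrho_0(x,y)=1+\kappa\chi_1(x)\sin\big((\Phi_{-\varsigma\chi(x)}y)_2\big).
\end{equation}
The cells are coupled by
\begin{equation}\label{box}
E=-\nabla_x\phi,\qquad \divg_x\langle V\rangle=0,\qquad \phi|_{x_1=0}=U(t),\qquad\phi|_{x_1=1}=0,
\end{equation}
with no flux through the other four faces. We call $U$ the voltage of the box.

Outside $\supp\chi$ the layers stay flat, and $\langle V\rangle=\mathbb A(x)E$, where $\mathbb A(x)$ is defined with $\kappa\chi_1(x)$ in place of $\kappa$. Thus $J$ is supported in $\supp\chi$. Since $\mathbb A\ee=\ee$, \eqref{box} says that $E=U\ee+\mathcal TJ$, where $\mathcal T$ is a fixed linear operator, bounded into $H^5(Q_4)$ on $H^5$ functions supported in $Q_0$. We work in the space
\[
\mathcal X=\{z=(\xi,\Omega):\ \xi,\nabla_y\xi,\Omega\in H^5(Q_0\times\T^2),\ \Omega\text{ has zero mean in }y_1\}.
\]
To define the equations on all of $\mathcal X$, we multiply $J$ by a cutoff in $C_c^\infty(Q_0)$ that equals $1$ on $\supp\chi$. If $\xi$ is small in some moving labels, \eqref{Jquad} allows us to solve for $E$. The box is then an ordinary differential equation in $\mathcal X$ driven by $U$, and Lemma \ref{spectrum} applies pointwise in $x$ to its linearization. The current through the box is
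\begin{equation}\label{law}
\int_Q\langle V_1\rangle\,dx=U-S,\qquad S=-\int_QJ_1\,dx=\gamma_1(z)U+\gamma_2(z).
\end{equation}
We call $S$ the \emph{source}. The smooth functions $\gamma_1,\gamma_2$ do not depend on the choice of moving labels, and $|\gamma_1|\lesssim\|\xi\|^2$, $|\gamma_2|\lesssim\|\xi\|\|\Omega\|$. A \emph{plain box} has $\varrho\equiv1$ and $S=0$.

The following definition involves constants $\eta_1,\eta_2$ and $\tau_0\ge10/\eta_1$, fixed in Lemma \ref{growth}.

\begin{definition}
A voltage $U$ is \emph{$\eta$-admissible} for the rate $r$ if there are a \emph{launch time} $t_0$ and a number $A>0$ such that
\[
\sn{A^{-1}U(t_0+\cdot/(rA))-\tau_0\exp(\cdot)}_0\le\eta\,\eta_2,
\]
and for $t\ge t'\ge t_0$ we have $U>0$ and $|\log(U(t)/U(t'))|\le\eta\,\eta_1(1+\tau(t)-\tau(t'))$.
\end{definition}

After the launch, the \emph{amplitude} of the box is $\alpha=\|(\xi,\Omega/U)\|_{\mathcal X}$, in the moving labels.

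\begin{lemma}\label{growth}
One can choose $\xi_*,\eta_1,\eta_2,\tau_0$ so that the following holds if $\alpha_0$ and $\varsigma$ are small. The implicit constants do not depend on $\alpha_0$, $\varsigma$ or $r$.

{\rm(i)} For any voltage, $\|\xi\|+\|\Omega\|/U^*\le C\varsigma\exp(Cr\int_{-\infty}^tU^*)$ as long as the right side is at most $\alpha_0$.

In {\rm(ii)--(iv)} the voltage is $1$-admissible, and the statements hold as long as $\alpha\le\alpha_0$.

{\rm(ii)} We have $\alpha(t_0)\simeq\varsigma$. For $t\ge t'\ge t_0$, with $\Delta\tau=\tau(t)-\tau(t')$,
\begin{gather*}
e^{0.9\lambda\Delta\tau}\lesssim\alpha(t)/\alpha(t')\lesssim e^{1.1\lambda\Delta\tau},\\
\gamma_1\simeq\alpha^2,\qquad\gamma_2\simeq\alpha^2U,\qquad S^*\lesssim\alpha^2U,\qquad r\int_{-\infty}^tS^*\lesssim\alpha^2 .
\end{gather*}

{\rm(iii)} Consider a sequence of boxes with total strain $\tau\to\infty$. If the oscillations of $\log U$ on the successive intervals of unit strain after the launch have sum $o(\tau)$, then $\log(\alpha/\varsigma)=(\lambda+o(1))\tau$.

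{\rm(iv)} There is a positive increasing function $\mathfrak s$ on $(-\infty,1]$, asymptotic to a multiple of $e^{\lambda t}$ at $-\infty$, with the following property. Consider a sequence of boxes with $r=1$, launch times tending to $-\infty$, and $U-\frac12(1+S)\to0$ locally uniformly. If $S(t')\to\mathfrak s(t')$ for some $t'$, then $\sn{S-\mathfrak s}_t\to0$ and $\alpha(t)\le\alpha_0/2$ for $t\le1$. If instead $S(0)\to0$, then $\sn{S/S(0)-e^{\lambda\cdot}}_t\to0$ for bounded $t$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{moving} and Gronwall's inequality, since $U^*$ is nondecreasing.

For (ii), use the strain as time and put $\tilde z=(\xi,\Omega/U)$. Over a step of length $h\le1$ on which $\log U$ oscillates by $\eta$, Duhamel's formula gives
\begin{equation}\label{step}
\tilde z(\tau+h)=(e^{hL}+\mathcal R)\tilde z(\tau)+O(\alpha^2),\qquad\|\mathcal R\|\lesssim\eta ,
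\end{equation}
where $\mathcal R$ is linear and acts on $y$ only. Let $P^+$ be the projection on $\cY^+$, and let $\theta$ be small. By Lemma \ref{spectrum}, if $\eta_1$ and $\alpha_0$ are small, then in an equivalent norm the cone $\{\|(1-P^+)z\|\le\theta\|P^+z\|\}$ is invariant under unit steps, and the stated growth bounds hold in it.

Let $z_{\rm lin}$ be the solution of the linearized cell problem with $z_{\rm lin}(-\infty)=(\xi_*,0)$. Suppose that $\tilde z_{\rm lin}(t_0)$ has size $\simeq1$ and lies in the cone of aperture $\theta/2$. Since $\tilde z(t_0)=\varsigma\chi\tilde z_{\rm lin}(t_0)+O(\varsigma^2)$, the growth bounds follow. Since $2\cdot0.9>1.1$, summing the errors in \eqref{step} gives
\begin{equation}\label{lin}
\tilde z=\varsigma\chi\,\tilde z_{\rm lin}+O(\alpha^2).
\end{equation}
So $\tilde z$ is within $C(\theta+\alpha)\alpha$ of the plane $\chi\cY^+$. For $\theta$ small, Lemma \ref{quadratic} gives the estimates of $\gamma_1$ and $\gamma_2$. Those of $S^*$ follow from the growth bounds and (i).

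We now choose $\xi_*$. Take $r=1$ and $U=e^t$, so that $\tau=e^t$ and $\|\mathcal R\|\lesssim1/\tau$. The stable space $\cY^-$ persists under this perturbation. Thus there is a nonzero divergence free solution $\xi^-$ of the linearized problem such that $\xi^-$ and $D\xi^-$ are $O(e^{-0.8\lambda\tau})$ as $t\to\infty$. As $t\to-\infty$, the equations show that $\xi^-=O(|t|)$ and that $D\xi^-$ tends to a divergence free field $\pi^-$. The function $\|\xi^-\|_a$ is convex and tends to $0$ at $+\infty$, so its slope at $-\infty$ is not zero. Hence $\pi^-\ne0$. Choose a smooth divergence free $\xi_*$ with $(\xi_*,\pi^-)_a\ne0$. Since $D\xi_{\rm lin}=O(e^t)$ at $-\infty$, the pairing \eqref{convex} of $\xi_{\rm lin}$ and $\xi^-$ is a nonzero constant. This forces $\|\tilde z_{\rm lin}\|\gtrsim e^{\lambda\tau/2}$. A solution that stays outside a cone around $\cY^+$ grows at most like $e^{0.2\lambda\tau}$. So $\tilde z_{\rm lin}$ lies in the cone of aperture $\theta/4$ at some strain $\tau_0\ge10/\eta_1$. Finally we choose $\eta_2$ by continuous dependence on $U$ before the launch. This proves (ii).

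Part (iii) holds because each unit step multiplies $\|P^+\tilde z\|$ by $e^\lambda+O(\eta+\alpha)$.

For (iv), the relation $U=\frac12(1+S)$ and \eqref{law} determine $U$ as a smooth function of $z$. In strain time, \eqref{moving} is then an autonomous semilinear equation. By the unstable manifold theorem it has a solution asymptotic to $\chi e^{\tau L}z^+$ at $-\infty$. Up to translations in time and in $y_1$, this solution does not depend on $z^+\in\cY^+\setminus\{0\}$. We let $\mathfrak s$ be its source, translated so that the amplitude is much smaller than $\alpha_0$ for $t\le1$. Now consider the given sequence at a time $-t_1$, where its amplitude $\alpha_1$ is small. By \eqref{step} and \eqref{lin}, the state is within $C\alpha_1^2+o(1)\alpha_1$ of $\chi\cY^+$, hence of a point of such a solution. At bounded times this distance is at most $C\alpha_1^{2-11/9}+o(1)$. Letting $t_1\to\infty$ gives locally uniform convergence, and the time translation is fixed by the value at $t'$. The tails are controlled by (ii). If $S(0)\to0$, the same argument applies with the linear equation.
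\end{proof}

We fix $\alpha_0$ so small that $|\gamma_1|\le1/4$ and $|\gamma_2|\le U/8$ in (ii), and that a $\frac12$-admissible voltage remains $1$-admissible, with room, after a perturbation bounded by $2S^*$.

\subsection{A network with voltage gain}

A \emph{network} is a finite connected oriented graph with two input and two output vertices. Each edge $e$ is a box with a conductance $c_e>0$. Its voltage $U_e$ is the drop of a potential along $e$, and its current is $c_e(U_e-S_e)$. We prescribe the input voltage $W(t)$ and the current $\sI(t)$ drawn at the output, and impose Kirchhoff's law. As long as $|\gamma_1|<1/2$ on all edges, this is at each time a network of positive resistors with current sources $c_e\gamma_2$. So the voltages are smooth functions of the states, linear in $W$, $\sI$ and the $\Omega_e$. In fixed labels the network is an ordinary differential equation with
\begin{equation}\label{netode}
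\|\partial_t\xi\|\lesssim\|\Omega\|+|W|+|\sI|,\qquad \|\partial_t\Omega\|\lesssim(\|\Omega\|+|W|+|\sI|)^2 .
\end{equation}

Let $\mathscr S$ be the class of positive continuous functions that are asymptotic to a positive multiple of $e^{\lambda t}$ at $-\infty$. Suppose that the network has a solution on $(-\infty,\theta_1]$ for $W=\mathfrak w\in\mathscr S$ and $\sI=0$. Gronwall's inequality gives $\eta_3>0$ with the following properties.

\begin{itemize}
\item[(N1)] If $t\le\theta_1$ and $\sn{W-\mathfrak w}_t+\sn{\sI}_t\le\eta_3$, the states stay near the given solution up to time $t$. They converge to it when these norms tend to zero. All voltages, currents and $\Omega_e$ are $O(W^*+\sI^*)$.
\item[(N2)] The last bound also holds if $\vartheta=\int_{-\infty}^t(W^*+\sI^*)\le\eta_3$. Then the $\xi_e$ move by $O(\vartheta)$, and the output voltage is $g_0W+O(\vartheta W^*+\sI^*)$ for a constant $g_0$.
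\item[(N3)] Suppose an extra current source $h$ is inserted, with $|h|\lesssim\mathfrak w$ and $\int|h|\to0$. Then the $\xi_e$ and $\Omega_e/\mathfrak w$ converge uniformly to those of the given solution.
\end{itemize}

Note also that if $\mathfrak u\in\mathscr S$ and $r\to\infty$, a voltage $(1+o(1))\mathfrak u$ is eventually $\frac14$-admissible for the rate $r$. The launch occurs when $r\mathfrak u=\lambda\tau_0$.

\begin{proposition}\label{booster}
After a time translation of $\mathfrak s$, there are $\theta_1>0$ and a network, called the \emph{booster}, which has a solution on $(-\infty,\theta_1]$ for $W=\mathfrak s/2$ and $\sI=0$, whose output voltage $\mathfrak b$ belongs to $\mathscr S$ and satisfies $G:=\mathfrak b(0)\ge16$.
\end{proposition}

\begin{proof}
We prove that there is an absolute constant $\delta>0$ with the following property. Let $\mathfrak w\in\mathscr S$ be defined slightly beyond a time $t_*$. Then some network transforms $\mathfrak w$ into an output in $\mathscr S$ that exceeds $(1+\delta)\mathfrak w(t_*)$ at a time arbitrarily close to $t_*$. The proposition follows by chaining finitely many such networks. Indeed, if all conductances of a new network are multiplied by a small factor, it draws an arbitrarily small current from the previous ones, and (N3) applies.

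\emph{The graph.} Take vertices $(i,k)$ with $0\le i\le l$ and $0\le k\le k_1$. Those with $k=0$ are identified and have potential $0$. Those with $k=k_1$ are identified and have potential $\mathfrak w$. Consecutive vertices of level $l$ are joined by plain boxes of conductance $q^l$. For $i<l$ and $0<k<k_1$, the vertex $(i,k)$ is joined to $(i+1,k\pm1)$ by boxes of conductance $q^i$. Only the \emph{descending} edges, from $(i,k)$ to $(i+1,k-1)$, will be layered. The output is the potential of a vertex $(0,k_0)$.

Let $q\to\infty$. Uniformly for $|\gamma_1|\le\frac12$ and $|\gamma_2|\le\mathfrak w$, the potentials differ by $o(\mathfrak w)$ from the solution of
\begin{equation}\label{walk}
\phi(l,k)=\frac{k\,\mathfrak w}{k_1},\qquad \phi(i,k)=\frac{\phi(i+1,k+1)+(1-\gamma_1)\phi(i+1,k-1)+\gamma_2}{2-\gamma_1},
\end{equation}
where $\gamma_1,\gamma_2$ belong to the descending edge at $(i,k)$. Suppose that, at some time, every descending edge satisfies
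\begin{equation}\label{fired}
c_1\le\gamma_1\le\tfrac12,\qquad c_1\mathfrak w/k_1\le\gamma_2\le\mathfrak w,
\end{equation}
with an absolute constant $c_1>0$. Then \eqref{walk} describes a random walk in $k$ that steps up with probability at least $1/(2-c_1)>1/2$. It earns at least $c_1\mathfrak w/(2k_1)$ at each step, and earns $\mathfrak w$ on reaching $k_1$. Choose $k_0$ large, $k_1=2k_0$, and then $l$ large. With probability close to $1$ the walk reaches $k_1$ before it reaches $0$ or level $l$, and this takes at least $k_1/2$ steps. Hence $\phi(0,k_0)\ge(1+c_1/5)\mathfrak w$. We fix $q$ large and take $\delta=c_1/10$.

\emph{The rates and seeds.} It remains to arrange \eqref{fired}. We start with plain boxes and replace the descending edges by layered boxes one at a time, in order of increasing $i$. When the turn of an edge $e$ comes, all higher levels are still plain. By \eqref{walk}, its voltage $\mathfrak u$ belongs to $\mathscr S$ and is close to $\mathfrak w/k_1$. Give it the rate $r$ and the seed
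\[
\varsigma=\exp\Big(-\lambda r\int_{-\infty}^{t_*}\mathfrak u\Big),
\]
and let $r\to\infty$. As long as its voltage is $1$-admissible and $\alpha\le\alpha_0$, Lemma \ref{growth} gives $|S_e|\lesssim\mathfrak w$ and $\int|S_e|\lesssim1/r$. By (N3), the other boxes are asymptotically undisturbed. Moreover $U_e=(1+o(1))\mathfrak u+\mu(t)S_e$ with $0\le\mu\le1$, since the rest of the network is passive at each instant. So the voltage does remain admissible. By Lemma \ref{growth}(iii), $\alpha$ reaches $\alpha_0/2$ at a time $t_*+o(1)$, which we take as the new $t_*$. At that time $e$ satisfies \eqref{fired} strictly, with $c_1\simeq\alpha_0^2$. For large $r$, so do the edges treated before. The solution extends slightly beyond the new $t_*$, and the induction continues.

At all earlier times we have $|\gamma_1|<\frac12$ and $-o(1)\le\gamma_2/\mathfrak w<1$ on every edge. So \eqref{walk} was applicable throughout, and the output belongs to $\mathscr S$.
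\end{proof}

\section{The ideal cascade}\label{S4}

\subsection{Stages}

Let $K$ be large. A \emph{stage} is the following network. Its input vertices are joined by a plain box of conductance $1$, called the \emph{gauge}, and by a resistor of fixed conductance, called the \emph{band}. They are also joined by two paths of two boxes each, all of conductance $1$, which form a Wheatstone bridge. The first box of the first path is the \emph{trigger}. It is layered, with rate $1$ and seed
\begin{equation}\label{trigseed}
\varsigma_K=\exp\Big(-\frac{\lambda K^2}2\int_{-\infty}^0\mathfrak b\Big).
\end{equation}
The other three boxes are plain. The midpoints of the second and first paths are the input of the booster, whose conductances are multiplied by $K^{-1/2}$. The output of the booster is the output of the stage.

In stage $j$, all conductances are multiplied by $K^{-j}$ and all rates by $K^{2j}$. Its output is the input of stage $j+1$. Let $\sU_j$ be its input voltage, and let $U$ and $\sS_j$ be the voltage and the source of its trigger. Let $W,\sI',\sI$ be the input voltage, input current and output current of its booster, in the units of Proposition \ref{booster}. Kirchhoff's law gives, with a fixed constant $c_2>0$,
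\begin{equation}\label{stage}
\begin{gathered}
U=\tfrac12(\sU_j+\sS_j-K^{-1/2}\sI'),\qquad W=\tfrac12\sS_j-K^{-1/2}\sI',\\
\sI=K^{-1/2}(c_2\sU_{j+1}-\tfrac12\sS_{j+1}).
\end{gathered}
\end{equation}

An \emph{ideal cascade} is a solution of these equations up to a time $T$, of one of two kinds. In the first, $j\in\mathbb Z$ and all boxes start from rest at $t=-\infty$. In the second, $j\ge1$, $t\ge0$ and $\sU_1\equiv1$. All boxes then start from rest, except that the first trigger starts from $\xi=0$, $\Omega=\varsigma_K\chi\,\Xi^+$. Here $\Xi^+$ is the function $\Xi$ of a nonzero element of $\cY^+$. This state has a nonzero unstable component, so it enters the cone of Lemma \ref{growth} after a bounded strain. We regard that time as its launch and its voltage as admissible; Lemma \ref{growth}(ii)--(iv) then applies to it.

\subsection{A self-improving set of conditions}

Let $s_*$ be small and $\Theta$ large. Suppose that increasing times $t_j\le T$ are given for $j\le n$, where $n=\infty$ is allowed. Put
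\[
A_j=\sU_j(t_j),\qquad\sigma_j=K^{2j}A_j,\qquad I_j=[t_j,t_{j+1}),\qquad I_n=[t_n,T].
\]
For a cascade of the second kind we add $t_0=0$ and $A_0=1/G$. For $t\in I_k$ we define
\begin{equation}\label{weights}
\begin{aligned}
&\omega_j=1,&&\beta_j=A_j&&\text{if }j\le k,\\
&\omega_j=K^{k-j}+\zeta_k,&&\beta_j=K^{-2j}\sigma_k\,\omega_j&&\text{if }j>k,
\end{aligned}
\end{equation}
where $\zeta_k=2^{-k}\zeta$. In this section $\zeta=0$. Consider the following conditions.

\begin{itemize}
\item[(C1)] For $j\le n$: $\ \sS_{j+1}\le s_*A_j$ on $I_j$, and $\sigma_j|I_j|\le\Theta$.
\item[(C2)] For all $j$: $\ |\sS_j|\le\sU_j^*+e^{-K}\beta_j$.
\item[(C3)] For every stage $j\le n$: $\ |\sU_j-A_j|\le K^{-1/4}A_j$ on $[t_j-K/\sigma_j,T]$.
\item[(C4)] For every stage $j\le n$: $\ \sS_j(t_j)=s_*A_{j-1}$, $\ G/2\le A_j/A_{j-1}\le2G$, and $\sigma_{j-1}|I_{j-1}|\ge1/\Theta$. Up to $t_j$, the voltage $\sU_j/2$ is $\frac12$-admissible for the rate $K^{2j}$. At the launch $\sU_j\ge K^{-3}A_j$, and from the launch to $t_j$ we have $\sS_j\le\sqrt{s_*}\,\sU_j$.
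\end{itemize}

We say that they hold \emph{with room} if two further statements are true. First, (C2), (C3) and the bound on $|I_n|$ hold with their right sides halved. Second, if $\sS_{n+1}(T)=s_*A_n$, then with $t_{n+1}=T$ all conditions hold for $n+1$, the new inequalities being strict.

\begin{proposition}\label{ideal}
If $s_*$ is small, $\Theta$ is large, and then $K$ is large, every ideal cascade that satisfies {\rm(C1)--(C4)} satisfies them with room. Moreover, every box of stage $j$ obeys
\begin{equation}\label{idealbound}
\|V(T)\|_{H^5(Q_4\times\T^2)}\le C_K\,\beta_j(T).
\end{equation}
\end{proposition}

\begin{proof}
In this proof $o(1)$ refers to $K\to\infty$, and constants are independent of $K$. Put $h_j=e^{-K}\beta_{j+1}$. As long as (N1) or (N2) applies to the booster of stage $j$, \eqref{stage} and (C2) give
\begin{equation}\label{loads}
\sU_{j+1}^*+K^{1/2}\Big(\big|U-\tfrac12(\sU_j+\sS_j)\big|+\big|W-\tfrac12\sS_j\big|+|\sI|\Big)\lesssim\sS_j^*+h_j .
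\end{equation}
By Lemma \ref{growth}(ii) and continuity in time, this has the following consequence. If $\sU_j/2$ is $\frac12$-admissible and $h_j$ is negligible on the scale of the launch, then $U$ is $1$-admissible and (N2) applies, as long as the amplitude of the trigger is below a fixed small constant.

\emph{Step 1. A stage $j\le n$.} Rescale so that $K^{2j}=A_j=1$. Then $\sn{h_j}_T\lesssim e^{-K}$, which is negligible. By (C4) the amplitude of the trigger is $O(s_*^{1/4})$ up to $t_j$, so the preceding remark applies. Since $\sS_j(t_j)\in[s_*/(2G),2s_*/G]$, we can choose the origin of time so that $\mathfrak s(t_j)=\sS_j(t_j)$. For $s_*$ small and $\Theta$ large, $-\Theta/4\le t_j\le-2$.

Let $T'=\min(T,\theta_1)$. By (C3) and \eqref{loads}, Lemma \ref{growth}(iv) applies as long as (N1) does, and its conclusion keeps the booster within the range of (N1). Therefore
\begin{equation}\label{conv}
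\sn{\sS_j-\mathfrak s}_{T'}+\sn{\sU_{j+1}-\mathfrak b}_{T'}=o(1).
\end{equation}
Now take any times $t'$ with $K^{-3}\le\sS_j(t')=o(1)$ in the range of (C3). By Lemma \ref{growth}(ii) they lie within $O(\log K)$ of $t_j$, and $\sS_j$ is exponentially small before that range. The last part of Lemma \ref{growth}(iv) and (N2) show that $\sU_{j+1}(t'+\cdot)/\sU_{j+1}(t')$ converges to $e^{\lambda\cdot}$ in each norm $\sn{\cdot}_t$. Together with \eqref{conv}, this shows that $\sU_{j+1}/2$ is $\frac14$-admissible for the rate $K^2$ up to $T'$, with $\sU_{j+1}\simeq K^{-2}$ at the launch. It also verifies the hypothesis of Lemma \ref{growth}(iii).

\emph{Step 2. The next trigger.} Let $\alpha$ be the amplitude of trigger $j+1$. As long as $\alpha\le s_*^{1/3}$, Lemma \ref{growth}(iii) and \eqref{trigseed} give
\[
\log\alpha(t)=\frac{\lambda K^2}2\Big(\int_0^t\mathfrak b+o(1)\Big).
\]
So $\alpha$ is exponentially small until a time $o(1)$, and it would reach $s_*^{1/3}$ at a time $o(1)$. At such times $\sS_{j+1}\simeq G\alpha^2$. By (C1), $\alpha^2\lesssim s_*$ up to the end of $I_j$, and $I_j$ ends no later than $o(1)$. If it ends with $\sS_{j+1}=s_*$, it ends at a time $o(1)$. In that case
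\[
A_{j+1}=G+o(1),\qquad |I_j|\ge1,\qquad \sS_{j+1}\lesssim s_*\sU_{j+1}\ \text{ from the launch to }t_{j+1},
\]
which gives (C4) for $j+1$ with strict inequalities. In all cases $|I_j|\le\Theta/2$. The later intervals have total length $O(K^{-2})$, so $T'=T$.

The first trigger of a cascade of the second kind is treated in the same way. It reaches its threshold at the time $\int_{-\infty}^0\mathfrak b+o(1)$, and we enlarge $\Theta$ accordingly.

\emph{Step 3. Condition {\rm(C3)} for $j+1$.} The interval in question has length $O(1/K)$. On it, the coefficients $\gamma_1,\gamma_2$ of stage $j$ vary by $O(1/K)$, the current $\sI$ varies by $O(K^{-1/2})$, and $\sU_j$ varies by at most $2K^{-1/4}$. By the maximum principle for networks of resistors, $\sU_{j+1}$ varies by at most
\[
2K^{-1/4}+O(K^{-1/2})\le\tfrac12K^{-1/4}A_{j+1}.
\]

\emph{Step 4. The stages $j\ge n+2$.} By Step 2, Lemma \ref{growth}(ii) and \eqref{loads}, we have $K^{2(n+2)}\int_{-\infty}^T\sU_{n+2}^*\lesssim s_*K^2$. If $s_*$ is small, Lemma \ref{growth}(i), \eqref{trigseed} and (N2) give
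\[
\sS_j^*\le e^{-K}(\sU_j^*+h_j),\qquad\sU_{j+1}^*\lesssim e^{-K}\sU_j^*+h_j
\]
for $j=n+2$. By induction the same holds for all larger $j$.

In every case we have found that $\sS_j^*\le\frac12\sU_j^*+O(K^{-1/2})h_j$, which improves (C2), and that $\sU_j^*(T)\le C_K\beta_j(T)$. Every box of stage $j$ has a bounded displacement in labels moved by a strain $O(K^2)$, and its voltage and $\Omega$ are $O(\sU_j^*+h_j)$. Returning to Eulerian variables gives \eqref{idealbound}.
\end{proof}

From now on $s_*$, $\Theta$ and $K$ are fixed, with $K\ge16G^2$.

\section{The initial data and elliptic estimates}\label{S5}

\subsection{Construction of the data}

All functions will be even, and all vector fields symmetric, under the three reflections in the coordinate planes. These symmetries are preserved by \eqref{vINS} and imply $v(t,0)=0$. It suffices to describe the data in the positive octant. For $j\ge1$ let
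\[
B_j=\{|x|<2K^{-j}\},\quad\Sigma_j=\{K^{-j}<|x|<2K^{-j}\},\quad\cA_j=\{K^{-j-1}<|x|<2K^{-j}\},
\]
and let $B_0=\R^3$, $\cA_0=\{|x|>K^{-1}\}$.

The planes $x_3=K^{-j}/4$ and $x_3=K^{-j}/2$ cut the \emph{casing} $\Sigma_j$ into three pieces. The middle one is the band, and the other two represent the input vertices of stage $j$. For each box $e$ of the stage, place a cube with sides parallel to the axes in $\{K^{-j}/2<|x|<K^{-j}\}$. Its side is $d_e=c_0c_eK^{-j}$, where $c_e$ is the conductance of $e$ in the stage. The small constant $c_0$, independent of $K$, allows the cubes to have disjoint closures.

To each vertex we attach a connected Lipschitz set, called a \emph{conductor}. It consists of plates covering the appropriate faces $x_1=\text{const}$ of the adjacent cubes, thin tubes joining these plates, and, for an input or output vertex, the corresponding piece of $\Sigma_j$ or $\Sigma_{j+1}$. In three dimensions this can be done so that distinct conductors have disjoint closures and touch the cubes and bands only along the prescribed faces. We arrange that the union $\mathcal D$ of all conductors, cubes and bands is locally Lipschitz, and that the configurations for different $j$ are dilates of each other. The only exception is that the band of $\Sigma_1$ is counted as a conductor. The complement of $\mathcal D$ is the \emph{insulator}.

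Let $b^M$ be equal to $M$ on the conductors, $1$ on the cubes and bands, and $1/M$ on the insulator. Choose a smooth self-similar $b_0$ with $b^M\le b_0\le M$ that differs from $b^M$ only in a \emph{thin set}. This is a neighborhood of the interfaces, of relative measure at most $M^{-4}$ in each $\cA_j$. In the coordinates $x\in Q$ of each layered box, replace $b_0$ on $Q_1$ by
\[
1/\varrho_0(x,x'/\eps_e),\qquad x'=(x_1,x_2),
\]
with $\varrho_0$ from \eqref{seed}. Here $1/\eps_e$ is the multiple of $6\pi$ nearest to $r_e(c_0c_e)^2/\eps$, and $r_e$ is the rate of $e$ in the stage. For the first trigger we take $\varsigma=0$ in \eqref{seed}. Set $\rho_0=1/b_0$.

In a box we use the \emph{box units} $x\in Q$ and $v^e=d_ev$. The initial velocity vanishes outside the first trigger, where
\[
v_0^e=E^0(x)+\eps_e\nabla_{x'}^\perp\big[\Psi(x,x'/\eps_e)\big],\qquad \nabla_y^\perp\Psi=\tfrac\kappa2\chi_1\sin y_2\,\ee+\varsigma_K\chi V^+ .
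\]
Here $\langle\Psi\rangle=0$, $V^+$ is the velocity of the mode $\Xi^+$, and $E^0\in C_c^\infty(Q_2)$ is divergence free and equals $\ee/2$ on $Q_1$. Since the input of stage $1$ is short-circuited, the field $E^0$ has the effect of the input $\sU_1\equiv1$ in \eqref{stage}.

We shall first work with smooth truncations $\rho_0^N=\rho_0^{\psi(K^N|x|)}$, where $\psi$ is smooth with values in $[0,1]$, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We then replace $\cA_N$ by $B_N$ and consider only $j\le N$. No constant depends on $N$.

\medskip
\noindent\emph{Order of the parameters.} A large constant $R$, depending on $K$, is fixed in Section \ref{S7}. The remaining parameters are
\[
M,\quad\eps,\quad\iota,\quad j_0,\quad\zeta,\quad\nu .
\]
We let them run through a sequence with $M,j_0\to\infty$ and $\eps,\iota,\zeta,\nu\to0$, each sufficiently fast in terms of those before it. From now on $o(1)$ refers to this sequence. Constants $C$ may depend on $K$ and $R$, constants $C_M$ also on $M$, and constants $C_\eps$ also on $\eps$. We write $\varpi$ for quantities that the choice of $\iota,j_0,\zeta,\nu$ makes as small as we wish in terms of $\eps$. In particular $C_\eps\varpi$ is again of the form $\varpi$.

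\subsection{Kirchhoff's law}

\begin{lemma}\label{kirchhoff}
Consider a fixed number of consecutive shells $\cA_j$, rescaled to unit size. Let $F$ be divergence free in these shells and in the ball that they surround. Suppose that $\sqrt{b_0}\nabla\phi$ is bounded in $L^2$ of the shells, that $F$ is bounded in $L^2$ of the cubes $Q_2$, and that $F+b_0\nabla\phi\to0$ in $L^2$ of the rest of the shells.

Then, along a subsequence and modulo a constant, $\phi$ converges weakly in $H^1(\mathcal D)$ to a function that is constant on each conductor. In each box and band the weak limit of $F$ is divergence free, with no flux into the insulator. The limit currents satisfy Kirchhoff's law at the conductors that lie compactly inside the shells, and the total current through each casing vanishes.
\end{lemma}

\begin{proof}
The first assertion follows from $b_0\gtrsim b^M$. The integral of $b_0$ over the insulator and the thin set tends to zero. By the Cauchy-Schwarz inequality, $F\to0$ in $L^1$ there. Now test $\divg F=0$ with Lipschitz functions that are constant near each conductor and in the inner ball, and pass to the limit.
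\end{proof}

\subsection{Shielding}

\begin{lemma}\label{decay}
There is $\eta_4>0$ such that the following holds far enough along the sequence of parameters. Let $2\le j\le N-4$. Let $b$ be bounded above and below by positive constants, with $|b/b_0-1|\le\eta_4$ on $\cA_j\cup\cA_{j+1}\cup\cA_{j+2}$. If $\divg(b\nabla\phi)=\divg f$ in $B_j$, then
\[
\|\sqrt b\,\nabla\phi\|_{L^2(B_{j+2})}\le K^{-20}\|\sqrt b\,\nabla\phi\|_{L^2(B_j)}+\|f/\sqrt b\|_{L^2(B_j)} .
\]
\end{lemma}

\begin{proof}
Comparing with the solution of the homogeneous equation with the same boundary values, we may assume $f=0$. A relative change of size $\eta$ in the coefficient changes the solution by $O(\eta)$ in the energy norm, with an absolute constant. Since $\varsigma_K\ll K^{-20}$, we may assume that $b=b_0$ on the three shells, with the seeds of the triggers removed. Rescale so that $B_j$ has radius $2$, and normalize the energy in $B_j$ to be $1$. We show that the energy in $B_{j+2}$ is $o(1)$.

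Apply Lemma \ref{kirchhoff} to $F=-b\nabla\phi$. By periodic homogenization, each box becomes a positive resistor, and each trigger has the same conductance as a plain box. The bridges are therefore balanced. Seen from its output, a stage is then a passive resistor, whatever its input voltage. Seen from its input, it is a passive resistor, whatever is attached to its output. So the input voltages of stages $j+1$ and $j+2$ vanish, and the limit potential is constant on stage $j+1$. After subtracting a constant, $\phi\to0$ in $L^2(\mathcal D\cap\cA_{j+1})$.

The functions $\phi/\sqrt M$ are bounded in $H^1(\cA_{j+1})$. Their limit vanishes on $\mathcal D$ and is harmonic in the insulator, which is enclosed between two casings. Hence the limit is zero. On the thin set, Sobolev's inequality gives $\int b\phi^2\lesssim M\cdot M^{-8/3}\cdot M$. Altogether $\int b\phi^2\to0$ on the complement of the conductors in $\cA_{j+1}$.

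Take a Lipschitz function $\psi$ supported in $B_{j+1}$, equal to $1$ on $B_{j+2}$ and constant on each conductor. Caccioppoli's inequality gives
\[
\int b\psi^2|\nabla\phi|^2\le4\int b\phi^2|\nabla\psi|^2\to0 .\qedhere
\]
\end{proof}

\section{A priori estimates}\label{S6}

Let $(\rho,v,p)$ be the smooth solution of \eqref{vINS} with data $(\rho_0^N,v_0)$. Put $v_j(t,x)=K^{-j}v(t,K^{-j}x)$. It solves \eqref{vINS} with $\eps K^{2j}$ and $\nu K^{2j}$ in place of $\eps$ and $\nu$. Norms of $v_j$ on a subset of $\cA_j$ are taken on the rescaled set. We denote by $\cA_j'$ the shell $\cA_j$ with the cubes $Q_2$ of its boxes removed.

\subsection{The bootstrap assumptions}

Suppose that times $0=t_0<\dots<t_n\le T$ are given. During $I_k$, we call the shell $j$ \emph{active} if $j\le k+j_0$, and \emph{dormant} otherwise. For an active stage we define, in box units,
\begin{equation}\label{observe}
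\sU_j=\frac1{|Q_0|}\int_{Q_0}v_1^e\,dx\ \text{ in the gauge},\qquad \sS_j=\int_{Q_2}(\rho-1)v_1^e\,dx\ \text{ in the trigger}.
\end{equation}
For a dormant stage both are set to $0$, and $\sU_1\equiv1$. This defines $A_j,\sigma_j$ and the weights \eqref{weights}.

In each box of an active stage we introduce a two-scale profile. Cut $v^e$ off between $Q_2$ and $Q_3$, and restore the divergence with the Bogovski\u{\i} operator of $Q_3\setminus\overline{Q_2}$. The result $\tilde v$ solves the equations on $\T^3=\R^3/\mathbb Z^3$ with a force $f_e$ supported in $\overline{Q_3}\setminus Q_2$. The density is extended by $1$ (see Lemma \ref{density}). Let $\nabla_e=\nabla_y+\eps_e\nabla_x$, and solve on $\T^3\times\T^2$
\begin{equation}\label{profile}
\left\{\begin{aligned}
&\partial_t\varrho+rV\cdot\nabla_e\varrho=0,\qquad\nabla_e\cdot V=0,\\
&\varrho(\partial_tV+rV\cdot\nabla_eV)+\nabla_eq=\tilde\nu\,\nabla_e\cdot\nabla_eV+f_e .
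\end{aligned}\right.
\end{equation}
Here $r=\eps/(d_e^2\eps_e)=(1+o(1))r_eK^{2j}$ and $\tilde\nu=\nu/(d_e\eps_e)^2$. At the time when the stage becomes active we take $V=\tilde v(x)$ and $\varrho=\varrho_0(x,y)+(\rho-\rho_0)(x)$. For the first trigger we take instead $V=E^0+\nabla_e^\perp\Psi$. On each torus $y-x'/\eps_e=\text{const}$, \eqref{profile} is the usual forced system. So it has a smooth local solution, and by uniqueness $(\rho,\tilde v)(t,x)=(\varrho,V)(t,x,x'/\eps_e)$.

Define
\[
\sN_j=\eps^{1/4}\|v_j\|_{H^6(\cA_j')}+\sum_{e}\|V_e\|_{H^5}\ \text{ if $j$ is active},\qquad\sN_j=\|v_j\|_{H^6(\cA_j)}\ \text{ if $j$ is dormant}.
\]
The \emph{core} $\mathcal C_k$ is the ball of radius $\ell_k=(\nu/\iota\sigma_k)^{1/2}$ about the origin. We assume that $K^{10-N}\le\ell_n$, and that the following hold on $[0,T]$.

\begin{itemize}
\item[(H1)] The functions \eqref{observe} satisfy (C1)--(C4).
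\item[(H2)] On each $I_k$: $\ \sN_j\le R\beta_j$ for active $j$, and $\|\sN_j\|_{L^2(I_k)}\le\beta_j\sigma_k^{-1/2}$ for dormant $j$.
\item[(H3)] On each $I_k$: $\ \|v\|_{L^6(\mathcal C_k)}\le\zeta_k\sigma_k\ell_k^{3/2}$, and $\|\nabla v\|_{L^2(I_k;L^\infty(\mathcal C_k))}\le\zeta_k\sigma_k^{1/2}$.
\end{itemize}

We state the estimates for $t\in I_n$; they hold likewise on the earlier intervals. By (C4), $8\le A_{k+1}/A_k\le\sqrt K/2$. Hence $\beta_j$ is nondecreasing in time. While $k<j$, the quantities $\omega_j\beta_j$ and $\beta_j\sigma_k^{-1/2}$ grow geometrically with $k$. Moreover
\begin{equation}\label{sums}
\int_0^tK^{2j}\beta_j\lesssim\omega_j+\zeta,\qquad K^n\ell_n=(\nu/\iota A_n)^{1/2}\le\varpi\zeta_nK^{-j_0}.
\end{equation}
In particular the core lies deep inside the dormant region.

\subsection{The density and the pressure}

\begin{lemma}\label{density}
In rescaled variables, particles in $\cA_j$ move by $O(\eps^{3/4})$. We have $\|\rho-\rho_0^N\|_{H^6}\le C_M\eps^{3/4}$ on $\cA_j'$, and $\|\rho-\rho_0^N\|_{H^6}\le\varpi$ on dormant shells. In active boxes,
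\[
\|\varrho\|_{H^5}\le C,\qquad\|\varrho-\varrho_0\|_{H^4}\le C\omega_j+\varpi .
\]
\end{lemma}

\begin{proof}
These are the usual estimates for the transport equation, combined with (H2) and \eqref{sums}. The first statement shows that the oscillating part of the density stays inside $Q_1$, and that $\rho=1$ on $Q_4\setminus Q_1$.
\end{proof}

Consequently Lemma \ref{decay} applies to $b=1/\rho(t)$ for $n+C\le j\le N-4$. Iterating it, we find that a finite energy solution of $\divg(b\nabla\phi)=\divg f$ in $\R^3$ satisfies
\begin{equation}\label{kernel}
\|\sqrt b\,\nabla\phi\|_{L^2(B_j)}\lesssim\sum_kK^{-10(j-\max(k,n))_+}\|f/\sqrt b\|_{L^2(\cA_k)} .
\end{equation}

\begin{lemma}\label{pressure}
We have $K^{j/2}\|\sqrt b\,\nabla p\|_{L^2(B_j)}\le P_j'+\nu K^{2j}P_j''$, where
\begin{align*}
&\|P_j'\|_{L^1(I_n)}\lesssim\omega_j\beta_j,&&\|P_j''\|_{L^2(I_n)}\le C_\eps\beta_j\sigma_n^{-1/2}&&\text{if }j>n,\\
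&\|P_j'\|_{L^1(I_n)}\lesssim K^{(j-n)/2}A_n\le2^{j-n}\beta_j,&&P_j''=0&&\text{if }j\le n .
\end{align*}
\end{lemma}

\begin{proof}
Apply \eqref{kernel} to $\phi=p$ and $f=\nu b\Delta v-\eps v\cdot\nabla v$. In an active box, $\eps v_k\cdot\nabla v_k$ is a bounded multiple of $V\cdot\nabla_eV$. Elsewhere the nonlinear term carries a factor $C_M\eps^{1/2}$. So
\[
\|\sqrt\rho f\|_{L^2(\cA_k)}\le K^{3k/2}\big(C\sN_k^2+C_M\nu\|v_k\|_{H^2(\cA_k)}\big),\qquad\|v_k\|_{H^2(\cA_k)}\le C_\eps\sN_k .
\]
The integral of the first term over $I_n$ is at most $CK^{-k/2}\omega_k\beta_k$ if $k>n$, and $CK^{-k/2}A_k\sigma_k/\sigma_n$ if $k\le n$. These numbers increase geometrically up to $k=n$. Afterwards they decrease geometrically, with ratio at least $K^{-5}$. Summing in \eqref{kernel} gives the bounds for $P_j'$. The second term gives
\begin{equation}\label{Psecond}
P_j''=C_M\sum_kK^{-10(j-\max(k,n))_+}K^{3(k-j)/2}\|v_k\|_{H^2(\cA_k)},
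\end{equation}
which is summed in the same way. For $j\le n$ its contribution has integral at most $C_\eps\nu K^{(j-n)/2}$ over $I_n$, and we include it in $P_j'$.
\end{proof}

\subsection{Shells outside the core}

Apply Lemma \ref{interior} on a neighborhood of a dormant shell. Its hypotheses follow from Lemma \ref{density}, and we obtain
\begin{equation}\label{dormant}
\sup_{[0,t]}\sN_j+\sqrt{\nu K^{2j}}\,\|\sN_j\|_{L^2(0,t)}\le C_\eps\big(\omega_j\beta_j+\sqrt{\nu K^{2j}}\,Y_j\big).
\end{equation}
Here $Y_j$ is the sum of the $L^2(0,t)$ norms of $P_k''$ and $\|v_k\|_{L^2(\cA_k)}$ over $|k-j|\le1$. Thus $Y_j\le C_\eps\beta_j\sigma_n^{-1/2}$. If the shell meets $\{|x|\ge\ell_n/2\}$, then $\nu K^{2j}\lesssim\iota\sigma_n$. Hence
\begin{equation}\label{outer}
\sN_j\le\varpi\beta_j\quad\text{on }I_n\text{, for dormant shells that meet }\{|x|\ge\ell_n/2\}.
\end{equation}

\begin{lemma}\label{active}
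For active $j$ and every box $e$ of stage $j$,
\[
\|v_j\|_{H^6(\cA_j')}\le C_M\beta_j,\qquad\|V_e\|_{H^6}\lesssim(\omega_j+\varpi)\beta_j,\qquad\|\varrho_e\|_{H^6}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{interior} on a neighborhood of $\cA_j'$ that avoids the cubes $Q_1$. There the density is bounded by $C_M$ in $H^6$, and the time integral of $\eps K^{2j}\|\nabla v_j\|_\infty$ is bounded by $C$. The viscous terms on the right side are at most $C_\eps\sqrt\nu K^{j_0}\beta_j$, which is negligible. This gives the first bound.

On $Q_4\setminus\overline{Q_1}$ the density equals $1$. So the same lemma, now with $s=10$ and a constant independent of $M$, gives $\|v^e\|_{H^{10}}\lesssim\omega_j\beta_j$ near $\overline{Q_3}\setminus Q_2$. The force $f_e$ consists of cutoff terms involving $v$, $\partial_tv$ and $p$ in this region, where $\Delta p=-\eps\operatorname{tr}(\nabla v)^2$. Interior elliptic estimates and Lemma \ref{pressure} give $\int\|f_e\|_{H^6}\,dt\lesssim\omega_j\beta_j$. Here and below, time integrals start when the stage becomes active. Over this period $\int\tilde\nu\,dt\le\varpi$.

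Write $\|\cdot\|_s$ for the norm of $H^s(\T^3\times\T^2)$, and $\dot V=\partial_tV+rV\cdot\nabla_eV$. The operator $\nabla_e$ has constant, uniformly bounded coefficients. Differentiating the equation for $q$ and using $\|\varrho\|_5\le C$, we get
\[
\|\dot V\|_s\lesssim r\|V\|_5\|V\|_{s+1}+\tilde\nu\|\nabla_eV\|_{s+1}+\|f_e\|_s,\qquad s\le5 .
\]
Apply up to six derivatives to \eqref{profile} and test with the same derivatives of $V$. The pressure drops out. With an equivalent norm, the usual commutator estimates give
\begin{align*}
\frac{d}{dt}\|V\|_6^2+\tilde\nu\|\nabla_eV\|_6^2&\lesssim\|V\|_6\big(r\|V\|_5\|V\|_6+\|\dot V\|_5+\|\varrho\|_6\|\dot V\|_3+\|f_e\|_6\big),\\
\frac{d}{dt}\|\varrho\|_6&\lesssim r\|V\|_5\|\varrho\|_6+r\|V\|_6 .
\end{align*}
The initial value of $V$ is controlled by \eqref{outer}, or by the data if $j\le j_0$. By Gronwall's inequality and \eqref{sums}, the first line gives $\|V(t)\|_6\lesssim(\omega_j+\varpi)\beta_j\sup_{t'\le t}\|\varrho(t')\|_6$. The second line then gives $\|\varrho\|_6\lesssim1$.
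\end{proof}

\subsection{The core}

\begin{lemma}\label{core}
The bounds {\rm(H3)}, and the bounds {\rm(H2)} for dormant shells, hold with an extra factor $\varpi$.
\end{lemma}

\begin{proof}
\emph{Step 1. The acceleration.} Let $w=\partial_tv$ and $\Lambda=|\nabla v|+|v|/|x|$. By Lemma \ref{density}, $|\nabla\rho|\le C_\eps\min(|x|^{-1},K^N)$. Hence
\[
\rho(\partial_tw+\eps v\cdot\nabla w)-\nu\Delta w+\nabla\partial_tp=g,\qquad|g|\le C_\eps\Lambda(|w|+\Lambda|v|).
\]
On $I_n$ write $\ell=\ell_n$, $\sigma=\sigma_n$, and use the weight
\[
\Gamma=\max\big\{\min\{1,(\ell/|x|)^8\},\,(K^n\ell)^8\big\}.
\]
It does not increase when $n$ increases. By \eqref{kernel}, the orthogonal projection $f/\sqrt b\mapsto\sqrt b\nabla\phi$ is bounded with the weight $\Gamma$, hence by duality with the weight $\Gamma^{-1}$. Let $\divg(b\nabla\phi)=\divg(\Gamma^2w)$. Then $\|\Gamma^{-1}\nabla\phi\|_2\le C_M\|\Gamma w\|_2$. The right side of the equation for $\phi$ vanishes in the core, so Lemma \ref{decay} also gives
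\[
\big\|\Gamma^{-1}|\nabla b|\,\nabla\phi\big\|_2\le C_\eps\ell^{-1}\|\Gamma w\|_2 .
\]
Test the equation for $w$ with the divergence free field $\Gamma^2w-b\nabla\phi$. Since $v$ and $w$ are divergence free,
\begin{gather*}
\int\partial_tw\cdot\nabla\phi=0,\qquad\int(v\cdot\nabla w)\cdot\nabla\phi=\int(w\cdot\nabla v)\cdot\nabla\phi,\\
\int\nabla w:\nabla(b\nabla\phi)=\int\curl w\cdot(\nabla b\times\nabla\phi).
\end{gather*}
We obtain
\[
\frac{d}{dt}\|\sqrt\rho\,\Gamma w\|_2^2+\nu\|\Gamma\nabla w\|_2^2\le C_\eps\iota\sigma\|\Gamma w\|_2^2+C_\eps\|\Gamma w\|_2\,\big\|\Gamma\Lambda(|w|+\Lambda|v|)\big\|_2 .
\]
On the dormant region, $\int_{I_n}\|\Lambda\|_\infty\le\varpi$ by \eqref{outer}, (H3) and $v(t,0)=0$. So the part of $\Lambda|w|$ in that region is handled by Gronwall's inequality, with a total factor at most $2$ on each interval. The other terms are sources. For $\Lambda|w|$ on active shells we use Lemma \ref{pressure} and the equation for $v$. For $\Lambda^2|v|$ we use (H2), \eqref{outer} and (H3). Their weighted norms in $L^1(I_n;L^2)$ add up to at most
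\[
C_\eps\ell^{5/2}\sigma^2\zeta_n^3+C_\eps\sum_{j\ge n,\ K^j\ell\le2}(K^j\ell)^8K^{-5j/2}\sigma^2\omega_j^3\le C_\eps\ell^{5/2}\sigma^2\zeta_n^3,
\]
because $\omega_j\lesssim\zeta_n/(K^j\ell)$ by \eqref{sums}. The last quantity is a constant multiple of $\sigma_n^{3/4}8^{-n}$, so it grows by a factor larger than $4$ when $n$ increases by one. It also bounds the initial value, since $\|\Gamma w(0)\|_2\le C_\eps\ell_0^8$. Summing over the intervals, we get
\begin{equation}\label{acc}
\|w\|_{L^\infty(I_n;L^2(\mathcal C_n))}+\sqrt\nu\,\|w\|_{L^2(I_n;L^6(\mathcal C_n))}\le C_\eps\ell^{5/2}\sigma^2\zeta_n^3 .
\end{equation}

\emph{Step 2. The velocity.} Regard the momentum equation as a stationary Stokes system in $\mathcal C_n$. Its boundary values are controlled by \eqref{outer}, where $\omega_j\lesssim\zeta_n$. The $W^{2,2}$ and $W^{2,6}$ estimates give
\begin{align*}
\|v\|_6+\ell^{1/2}\|\nabla v\|_3&\le\varpi\zeta_n\sigma\ell^{3/2}+C_M\nu^{-1}\ell\,\big(\|w\|_2+\|v\|_6\|\nabla v\|_3\big),\\
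\|\nabla v\|_\infty&\le\varpi\zeta_n\sigma+C_M\nu^{-1}\ell^{1/2}\big(\|w\|_6+\|v\|_6\|\nabla v\|_\infty\big),
\end{align*}
with Lebesgue norms on $\mathcal C_n$. By (H3), $\nu^{-1}\ell^{1/2}\|v\|_6\le\zeta/\iota$, so the nonlinear terms are absorbed. By \eqref{acc}, the terms containing $w$ are at most $C_\eps\iota^{-3/2}\zeta^2$ times the bounds in (H3). This improves (H3) by a factor $\varpi$.

\emph{Step 3. The shells inside the core.} For these shells, Step 2 and $v(t,0)=0$ give $\|v_k\|_{L^2(I_n;L^2(\cA_k))}\le\varpi\beta_k\sigma^{-1/2}$. By interpolation with (H2), the same holds in $H^2$. The other dormant shells satisfy \eqref{outer}. If $\cA_j\subset\{|x|<\ell/2\}$, the active shells contribute a fraction $\varpi$ to \eqref{Psecond}, by \eqref{sums}. All this holds on the earlier intervals as well. Hence $Y_j\le\varpi\beta_j\sigma^{-1/2}$.

Now use the first term on the left of \eqref{dormant} if $\nu K^{2j}\le\sigma$, and the second otherwise. In both cases
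\[
\|\sN_j\|_{L^2(I_n)}\le C_\eps\big(\omega_j\beta_j\sigma^{-1/2}+Y_j\big)\le\varpi\beta_j\sigma^{-1/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{S7}

We fix $R$ much larger than the constant in \eqref{idealbound} times the number of boxes in a stage, and so large that (H2) holds strictly at $t=0$.

\begin{proposition}\label{closing}
Far enough along the sequence of parameters, the following holds for all $N,n,T$ with $K^{10-N}\le\ell_n$. If {\rm(H1)--(H3)} hold on $[0,T]$, then $\sN_j(T)<R\beta_j(T)$ for all active $j$. The inequalities {\rm(C2)}, {\rm(C3)} at time $T$ and the bound on $|I_n|$ are strict. If $\sS_{n+1}(T)=s_*A_n$, then with $t_{n+1}=T$ the conditions {\rm(C1)--(C4)} hold for $n+1$, the new inequalities being strict.
\end{proposition}

\begin{proof}
Suppose that, along a subsequence, one of these assertions fails for a stage $j$. If $j-n\to\infty$, the assertions that concern this stage are the bound on $\sN_j$ and (C2). Both follow from Lemma \ref{active}, which gives $\sN_j=o(1)\beta_j$. So we may assume that $j-n$ is bounded above.

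Let $k=\min(j,n)$. Shift the indices by $k$, translate $T$ to $0$, and rescale so that $K^k$ and $A_k$ become $1$. This leaves $\eps$ unchanged and divides $\nu$ by $A_k$. Along a further subsequence, the times $t_i$ and the numbers $A_i$ converge, and the shifted $n$ converges in $\mathbb N\cup\{\infty\}$. We claim that the profiles converge to an ideal cascade. It is of the first kind if $k\to\infty$, and of the second kind otherwise.

Fix a stage and a bounded time interval. The stage is eventually active there. By Lemma \ref{active}, its profiles are bounded in $H^6$. In the proof of Lemma \ref{pressure}, the nonlinear terms of active shells are bounded pointwise on each $I_i$, and all other terms are $o(1)$ in $L^1$. The integrals over the late intervals $I_i$ are geometrically small. So the profiles are equicontinuous in time, and a subsequence converges uniformly in $H^5$. By \eqref{sums} and Lemma \ref{density}, the limits start from the prescribed states, and the convergence holds in the norms $\sn{\cdot}_T$. Since $\nabla_e\to\nabla_y$, $\tilde\nu\to0$ and $f_e$ does not depend on $y$, the limits solve \eqref{cell} with $E=\langle\varrho V\rangle$. Their $H^6$ bounds show that the corresponding Lagrangian states belong to $\mathcal X$.

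For $t'<t$ put $\phi=\int_{t'}^tp$ and $F=v(t)-v(t')$. By Lemma \ref{pressure}, $\sqrt{b_0}\nabla\phi$ is bounded in $L^2$ on each shell. Outside the cubes $Q_2$ we have $F+b_0\nabla\phi\to0$ in $L^2$, by \eqref{vINS} and Lemmas \ref{density} and \ref{active}. So Lemma \ref{kirchhoff} applies. In $Q_2$ the weak limits of $v$ and $\rho v$ are $\langle V\rangle$ and $E$. The conservative form of the momentum equation,
\[
\partial_t(\rho v)+\nabla p=\nu\Delta v-\eps\divg(\rho v\otimes v),
\]
gives $E(t)-E(t')=-\nabla\phi$ in the limit. Letting $t'$ tend to the initial time, we obtain \eqref{box} in each box, with the additional field $E^0$ in the first trigger, and Kirchhoff's law. This proves the claim.

The functions \eqref{observe} converge to the voltages $\sU_i$ and the sources $\sS_i$ of the limit, because $\langle(\varrho-1)V_1\rangle=-J_1$. The conditions (C1)--(C4) pass to the limit, with $\zeta=0$. In particular, the lower bound at the launch and (H2) keep the launch parameters in a compact set. Proposition \ref{ideal} now shows that the limit satisfies these conditions with room, and satisfies \eqref{idealbound}. Also $\eps^{1/4}\|v_j\|_{H^6(\cA_j')}=o(1)\beta_j$ by Lemma \ref{active}. By the convergence, all assertions for stage $j$ hold far along the subsequence. This is a contradiction.
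\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{smooth}]
Fix the parameters so that Lemma \ref{core} and Proposition \ref{closing} hold, with $\varpi\le\frac12$. The assumptions (H1)--(H3) hold for $n=0$ and small $T$. Define $t_{n+1}$ as the first time after $t_n$ at which $\sS_{n+1}=s_*A_n$.

For fixed $N$ the assumptions involve finitely many continuous functions of $T$. As long as they hold, the solution and the profiles can be continued, by Lemmas \ref{local} and \ref{active}. By Lemma \ref{core} and Proposition \ref{closing}, they persist until $t_{n+1}$, and this time occurs before $t_n+\Theta/\sigma_n$. They then hold at the start of $I_{n+1}$. Indeed, the weights $\beta_j$ and $\zeta_n\sigma_n\ell_n^{3/2}$ do not decrease, and the shell that becomes active satisfies \eqref{outer}. The induction continues as long as $K^{10-N}\le\ell_n$, hence up to an index that tends to infinity with $N$.

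On $I_n$, condition (C3) says that the mean of $v_1$ over a cube of side $\simeq K^{-n}$, at distance $\simeq K^{-n}$ from the origin, is at least $cK^nA_n$. Since $v(t,0)=0$,
\begin{equation}\label{lower}
\|v(t)\|_3\gtrsim A_n\gtrsim8^n\quad\text{on }I_n,\qquad\int_{I_n}\|\nabla v\|_\infty\,dt\gtrsim\sigma_n|I_n|\gtrsim1 .
\end{equation}
On the other hand $\sum_n|I_n|\le\Theta\sum_n\sigma_n^{-1}\le C$. After rescaling the viscosity and the density at infinity to $1$, this proves Theorem \ref{smooth}.

Now let $N\to\infty$. Along a subsequence all $t_n$ and $A_n$ converge; put $T^*=\lim t_n<\infty$. For fixed $n$, (H2), (H3) and \eqref{outer} bound $\int_0^{t_n}\|v\|_\infty^2\,dt$ independently of $N$. By Lemma \ref{local} and compactness, the solutions converge, the velocities locally uniformly, to a strong solution on $[0,T^*)$ with data $(\rho_0,v_0)$. The lower bounds on the means pass to the limit, so this solution satisfies \eqref{lower} for every $n$. It therefore has no strong continuation beyond $T^*$, and by uniqueness it is the maximal solution.

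Finally, summing \eqref{lower} gives $\int_0^{T^*}\|\nabla v\|_\infty\,dt=\infty$. For $t\in I_n$ we have $T^*-t\ge|I_{n+1}|\gtrsim(2GK^2)^{-n}$, which gives the lower bound in $L^3$ with $\gamma=\log8/\log(2GK^2)$. The same rescaling completes the proof of Theorem \ref{main}.
\end{proof}

\appendix

\section{Proof of the interior estimate}\label{App}

\begin{proof}[Proof of Lemma \ref{interior}]
Choose nested Lipschitz cutoffs $\psi_0,\dots,\psi_s$ between $O$ and $O'$, and transport them by the flow of $\bar\eps v$. By the hypotheses they stay uniformly Lipschitz and equal to $1$ on $O'$. Also $\supp\psi_k$ stays at a fixed distance from the complement of $O_k$, where $O_0=O$ and $O_k=\{\psi_{k-1}=1\}$. Put $\chi_k=\psi_k^{k+1}$ and $y_k=\|\sqrt\rho\,\chi_k\nabla^kv\|_2$. Let $\dot v=\partial_tv+\bar\eps v\cdot\nabla v$ and $\mathsf L=\bar\eps\|\nabla v\|_{L^\infty(O)}$. For $|\alpha|=k$,
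\[
\rho(\partial_t+\bar\eps v\cdot\nabla)\partial^\alpha v-\bar\nu\Delta\partial^\alpha v+\nabla\partial^\alpha p=-[\partial^\alpha,\rho]\dot v-\bar\eps\rho\,[\partial^\alpha,v\cdot\nabla]v .
\]
We test with $\chi_k^2\partial^\alpha v$. For $k\ge1$ we need three estimates.

First, $\divg(b\nabla p)=\bar\nu\nabla b\cdot\Delta v-\bar\eps\operatorname{tr}(\nabla v)^2$. Interior elliptic regularity gives, on a neighborhood of $\supp\psi_k$,
\[
\|\nabla p\|_{H^{k-1}}\lesssim\Pi_k:=\|\nabla p\|_{L^2(O)}+\bar\nu\|v\|_{H^k(O_k)}+\mathsf L\|v\|_{H^{k-1}(O_k)} .
\]
After an integration by parts, the pressure term is therefore $O(\Pi_ky_k)$.

Second, $\dot v=b(\bar\nu\Delta v-\nabla p)$, and $\nabla\rho$ is bounded in $H^{s-1}$ with $s\ge4$. Hence
\[
\|\chi_k[\partial^\alpha,\rho]\dot v\|_2\lesssim\bar\nu\|\chi_k\nabla^{k+1}v\|_2+\Pi_k .
\]

Third, cover $\{\psi_k>0\}$, with bounded overlap, by balls whose radii are comparable to $\psi_k$. Apply the Gagliardo-Nirenberg inequalities to $\nabla v$ on each ball and sum. This gives
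\[
\bar\eps\|\chi_k[\partial^\alpha,v\cdot\nabla]v\|_2\lesssim\mathsf L\big(y_k+\|v\|_{H^{k-1}(O_k)}\big).
\]

Since $y_k\lesssim\|v\|_{H^k(O_k)}$, Young's inequality yields
\begin{multline*}
\frac{d}{dt}y_k^2+\bar\nu\|\chi_k\nabla^{k+1}v\|_2^2\\
\lesssim\bar\nu\big(\|v\|_{H^k(O_k)}^2+(P'')^2\big)+y_k\big(P'+\mathsf Ly_k+\mathsf L\|v\|_{H^{k-1}(O_k)}\big).
\end{multline*}
For $k=0$ the same inequality holds without the terms containing $\mathsf L$. For $k\ge1$, the quantities $\bar\nu\int\|v\|^2_{H^k(O_k)}\,dt$ and $\sup_t\|v\|_{H^{k-1}(O_k)}$ are controlled by the estimates of lower order. Gronwall's inequality and induction on $k$ finish the proof.
\end{proof}

\end{document}
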